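\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.2em,label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}\newcommand{\fs}{\mathfrak s}\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\fu}{\mathfrak u}
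\newcommand{\DD}{\mathcal D}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\sHom}{\mathcal Hom}\newcommand{\ori}{\mathrm{or}}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\Fl}{Fl}

\title{Distinguished representations of real symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
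\begin{abstract}
Let $(G,H)$ be a real reductive symmetric pair. We classify the irreducible
representations of $G$ with regular infinitesimal character that carry an
$H$-invariant linear form, and we identify the space of these forms. If
$G/H$ has the same rank as $G$, the infinitesimal character may be arbitrary.
A representation is given by a line bundle on an orbit in a flag variety. Its
invariant forms are the invariant cycles on the real points of the orbit that
lift to the intersection homology of the orbit closure. An explicit rule
counts the cycles, and the obstructions to lifting are classes of real links,
indexed by Kazhdan--Lusztig--Vogan coefficients. We deduce a closed
multiplicity formula for the cohomological unitary representations. For
complex symmetric pairs, where the multiplicity is known to be at most one,
we decide when it equals one at every regular infinitesimal character.
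\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}\label{sec:intro}
Let $G$ be the group of real points of a connected reductive algebraic group
$G_\C$ defined over $\R$. Let $\sigma$ be an algebraic involution defined
over $\R$, and let $H$ be an open subgroup of $G^\sigma$. An irreducible
Casselman--Wallach representation $\pi$ of $G$ is \emph{distinguished} if
$\Hom_H(\pi,\C)\ne0$. Fix a Cartan involution $\theta$ commuting with
$\sigma$, and put $K=G^\theta$ and $C=K\cap H$. The antiholomorphic
involution
\[
 \tau(g)=\sigma\theta(\bar g)\qquad(g\in G_\C)
\]
defines the dual real form $G^d$ of Flensted-Jensen. It preserves $K_\C$, and
we put $H^d=C\cdot(K_\C^\tau)^\circ$. For a minimal parabolic subgroup
$P=MAN$ of $G^d$, set
\[
 Y=G_\C/P_\C,\qquad Y_\R=Y^\tau=G^d/P.
\]
We call $\sigma$ \emph{split} if $G^d$ is split, that is, if $G/H$ and $G$
have the same rank.

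The characters of the algebra of invariant differential operators on $G/H$
are indexed by the dominant $\nu\in\fa^*$. Write $\Hom_H(\pi,\C)_\nu$ for the
corresponding eigenspace. It vanishes unless $\pi$ has infinitesimal
character $\nu+\rho_M$. Each $\nu$ also defines a sheaf $\DD_\nu$ of twisted
differential operators on $Y$. The simple $K_\C$-equivariant
$\DD_\nu$-modules $\cM_\gamma$ are indexed by a finite set $\cP_\nu$ of pairs
$\gamma=(O,\kappa)$, where $O$ is a $K_\C$-orbit and $\kappa$ is an
equivariant line bundle on it. When $\Gamma(Y,\cM_\gamma)$ is irreducible, we
write $\pi_\gamma$ for its globalization.

Put $O_\R=O\cap Y_\R$. This is empty or a manifold of dimension
$d=\dim_\C O$. Near $O_\R$, the solutions of $\cM_\gamma$ define a rank one
local system $\cE_\gamma$ on $O$; see Section~\ref{sec:cycles}. Consider
\begin{equation}\label{eq:spaces}
 Z(\gamma)=H_d^{BM}(O_\R,\cE_\gamma),\qquad
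 \IH(\gamma)=H^0_{\overline O\cap Y_\R}\bigl(\IC(\overline O,\cE_\gamma)\bigr).
\end{equation}
The elements of $Z(\gamma)$ are the \emph{real cycles}. The space
$\IH(\gamma)$ is the middle intersection homology of a regular neighborhood
of the real locus in $\overline O$, and it has a restriction map to
$Z(\gamma)$. Let $n(\gamma)$ be the number of $H^d$-orbits $H^dy\subset O_\R$
such that a maximal compact subgroup of the stabilizer $H^d_y$ acts trivially
on $\kappa_y$. For $\delta$ supported on the boundary of $O$, let
$\mu(\delta,\gamma)$ be the integer defined in \eqref{eq:mu}. At integral
infinitesimal character it is the usual top coefficient of the
Kazhdan--Lusztig--Vogan polynomial \cite{LV}.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible Casselman--Wallach representation of $G$. Assume
that its infinitesimal character is regular, or that $\sigma$ is split. Then
$\Hom_H(\pi,\C)=\bigoplus_\nu\Hom_H(\pi,\C)_\nu$, and the summand indexed by
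$\nu$ vanishes unless $\pi=\pi_\gamma$ for some $\gamma\in\cP_\nu$. In that
case the following hold.
\begin{enumerate}
\item There is a canonical isomorphism
$\Hom_H(\pi_\gamma,\C)_\nu\simeq\IH(\gamma)^C$.
\item Restriction embeds $\IH(\gamma)^C$ in $Z(\gamma)^C$, which has dimension
$n(\gamma)$.
\item The image consists of the invariant real cycles whose links along the
successive boundary orbits vanish in the intersection homology of the links
of $\overline O$. In particular,
\[
 n(\gamma)-\sum_{\delta}\mu(\delta,\gamma)\,n(\delta)
 \;\le\;\dim\Hom_H(\pi_\gamma,\C)_\nu\;\le\;n(\gamma).
\]
\end{enumerate}
\end{theorem}

The conditions in (iii) are spelled out in
Proposition~\ref{prop:obstruction}. For compact $G$ the theorem is the
Cartan--Helgason theorem. For $H=K$ it gives the spherical representations.

The hypothesis cannot be omitted. Take $G=\PGL_2(\C)$ and $H=K$. The
spherical principal series with infinitesimal character zero is attached to
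the diagonal of $\PP^1\times\PP^1$, which has no real points. For singular
infinitesimal character and nonsplit $\sigma$, we obtain only the less
explicit formula of Proposition~\ref{prop:general}.

The first consequence concerns the unitary representations with nonzero
cohomology \cite{VZ}. Write $\fg=\fk\oplus\fs$ for the complexified Cartan
decomposition. Let $\fq=\fl\oplus\fu$ be a $\theta$-stable parabolic
subalgebra and $L$ its normalizer in $G$. Let $\lambda$ be a character of $L$
whose differential vanishes on $\fl\cap\fs$ and is dominant integral. Call
$(\fq,\lambda)$ \emph{maximal} if there is no $\theta$-stable parabolic
subalgebra $\fl'\oplus\fu'\supsetneq\fq$ such that $\fu'\cap\fs=\fu\cap\fs$
and $\lambda$ is orthogonal to the roots of $\fl'$. By induction in stages,
every $A_\fq(\lambda)$ comes from a maximal pair. The character
$\lambda\otimes\det(\fu\cap\fs)$ of $L\cap K$ defines a $K$-equivariant line
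bundle on $\Ad(K)\fq$. Let $n(\fq,\lambda)$ be the number of $C$-orbits on
\[
 \{\fq'\in\Ad(K)\fq:\sigma\fq'=\overline{\fq'}\}
\]
whose stabilizers act trivially on the fibres of this bundle.

\begin{corollary}\label{cor:cohom}
For every symmetric pair $(G,H)$ and every maximal pair $(\fq,\lambda)$,
\[
 \dim\Hom_H(A_\fq(\lambda),\C)=n(\fq,\lambda).
\]
\end{corollary}

The second consequence concerns complex symmetric pairs. Let $G$ be a
connected complex reductive group, $\sigma$ a complex algebraic involution,
and $H=G^\sigma$. Then $G^d=G_1\times G_1$, where $G_1$ is the real form of
$G$ with Cartan involution $\sigma$. Objects attached to $G_1$ carry the
subscript $1$, and we write $\nu=(\nu',\nu'')$. Let $W_1$ be the restricted
Weyl group. Let $\Lambda\subset\fa_1^*$ be the lattice of algebraic
characters of $(M_1A_1)_\C$ that are trivial on $M_1$. For $\eta\in\fa_1^*$,
define a function on $G_1/K_1$ by
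\[
 e_\eta(naK_1)=a^{-\eta-\rho_1}\qquad(n\in N_1,\ a\in A_1).
\]

\begin{corollary}\label{cor:complex}
Let $(G,H)$ be a complex symmetric pair, and let $\nu$ be dominant with
$\nu+\rho_M$ regular. For each $w\in W_1$ with $\nu'+w\nu''\in\Lambda$,
exactly one irreducible representation $\pi_w$ is attached to the Bruhat
orbit of $w$. For every other irreducible $\pi$ one has
$\Hom_H(\pi,\C)_\nu=0$. The space $\Hom_H(\pi_w,\C)_\nu$ has dimension at
most one, and the following are equivalent.
\begin{enumerate}
\item $\Hom_H(\pi_w,\C)_\nu\ne0$.
\item The twisted fundamental cycle of the real Schubert cell of $w$ lifts to
the intersection homology of the Schubert variety, with support in the real
locus.
\item The function $e_{w\nu''}$ generates an irreducible $U(\fg_1)$-module.
\end{enumerate}
They hold for all such $w$ if $\nu+\rho_M$ is integral and every restricted
root of $G_1$ has even multiplicity.
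\end{corollary}

For $(\GL_n(\C),\Or_n(\C))$, the function in (iii) is a product of powers of
principal minors of a positive definite matrix. Condition (ii) is stronger
than orientability. Proposition~\ref{prop:quadric} exhibits, for even $n$, a
representation of $\SO_n(\C)$ whose only obstruction lies in codimension
$n-3$ and is an Euler characteristic. For $p,q\ge3$ with $p+q=n$, it is
distinguished by $\mathrm S(\Or_p\times\Or_q)$ exactly when $p$ is odd.

Two lines of earlier work lead to these questions. The first bounds
multiplicities by means of invariant distributions. Following Aizenbud and
Gourevitch \cite{AG}, Li, Xiao and Yu \cite{LXY} proved regularity and van
Dijk's conjecture for complex symmetric pairs. Multiplicity one for these
pairs is proved by Ge \cite{Ge}. That method does not say which
representations are distinguished.

The second line treats particular families. The discrete series of $G/H$ were
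found by Flensted-Jensen \cite{FJ} and by Oshima and Matsuki \cite{OM}, and
the rest of the $L^2$ spectrum is described in \cite{Delorme,BS}. Sun
\cite{Sun} constructed invariant forms on cohomologically induced
representations, using parabolic subalgebras of the kind counted in
Corollary~\ref{cor:cohom}. Recent work on induced representations and
standard modules includes \cite{CC,HP}. We know of no earlier description of
the invariant forms on a general irreducible quotient of a standard module.

Several ideas in the proof are borrowed. The use of hyperfunctions supported
on $H^d$-orbits in $G^d/P$ comes from \cite{FJ,OM}. Bien \cite{Bien} studied
spherical representations by localization on partial flag varieties. The use
of solution complexes to compute intertwining operators follows Kashiwara and
Schmid \cite{KS}. A different localization, on $G_\C/H_\C$, is applied to
multiplicities in \cite{Li}. Our contribution is the description of the
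invariant forms by real cycles and their local obstructions, with its
consequences. The vanishing condition resembles Petrovsky's condition for
lacunas \cite{ABG}.

\subsection{The proof}
Section~\ref{sec:dual} transfers the problem to the Riemannian symmetric
space of $G^d$. There the Poisson transform identifies an invariant form on
$\pi$ with a hyperfunction solution, on $Y_\R$, of the localization of $\pi$
to $Y$.

The Poisson transform needs $\nu$ to be dominant for the restricted roots,
whereas localization needs $\nu+\rho_M$ to be integrally dominant for all
roots. Section~\ref{sec:local} shows that the first condition implies the
second at a regular infinitesimal character. The localization is then simple
or zero. For split $\sigma$ and singular $\nu$ it may have further
composition factors. Their solutions change sign around a real circle, so
they contribute nothing.

The central observation is in Section~\ref{sec:cycles}. The real points of a
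complex stratum of dimension $e$ have real codimension $e$ in it. This shift
cancels the shift in the definition of a perverse sheaf. For an intersection
complex, the open stratum therefore contributes from degree zero and every
other stratum from degree one. Degree zero gives the cycles, and degree one
gives the obstructions.

Sections~\ref{sec:closed} and~\ref{sec:complex} compute the cycles on closed
orbits and on Bruhat orbits. The theorem and its corollaries are deduced in
Section~\ref{sec:completion}.

\subsection{Conventions}
Gothic letters denote complexified Lie algebras, and $\fg=\fh\oplus\fp$ is
the decomposition under $\sigma$. We use $\sigma$ as the Cartan involution of
$G^d$. Thus $K^d=(G^d)^\sigma$ is a maximal compact subgroup containing $C$,
its complexified Lie algebra is $\fh$, and $M\subset K^d$, $\fa\subset\fp$.
Extend $\fa$ to a Cartan subalgebra $\ft\subset\fm\oplus\fa$, and extend
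forms on $\fa$ by zero on $\ft\cap\fm$. Choose compatible positive systems
for which the roots of $N$ are \emph{negative}. The half sum of the positive
roots is $\rho+\rho_M$, with $\rho\in\fa^*$ and $\rho_M$ the half sum for
$\fm$. The Weyl groups of $\ft$ and $\fa$ are $W$ and $W_\fa$.

An element $\nu\in\fa^*$ is \emph{dominant} if, for every positive restricted
root $\beta$, the number $z=\langle\nu,\beta^\vee\rangle$ satisfies
$\operatorname{Re}z>0$ or lies in $\ii\R_{\ge0}$. Each $W_\fa$-orbit contains
one dominant element. We write $\Fl$ for the full flag variety and $p_\alpha$
for its $\PP^1$-fibration attached to a simple root $\alpha$. Intersection
complexes are normalized to be perverse. Algebraic $\DD$-modules are
analytified without comment when their solutions are taken.

\section{The dual Riemannian space}\label{sec:dual}
In this section $\pi$ is any irreducible Casselman--Wallach representation,
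and $V$ is its $(\fg,K)$-module. We express its invariant forms as
hyperfunction solutions of a $\DD_\nu$-module. By the automatic continuity
theorem \cite[Theorem~1]{BaD}, \cite[Theorem~1]{BrD}, restriction gives
\begin{equation}\label{eq:auto}
 \Hom_H(\pi,\C)=\Hom_{\fh,C}(V,\C).
\end{equation}
Put $X^d=G^d/K^d$, with base point $o$. The first lemma is Flensted-Jensen's
duality \cite{FJ}. We give the argument because our groups may be
disconnected.

\begin{lemma}\label{lem:duality}
Evaluation at $o$ is an isomorphism
$\Hom_{\fg,C}(V,C^\omega(X^d))\to\Hom_H(\pi,\C)$.
\end{lemma}
\begin{proof}
The map is defined by \eqref{eq:auto}. It is injective because $X^d$ is
connected and an analytic function is determined by its derivatives at $o$.

Let $\xi\in\Hom_H(\pi,\C)$. For $v\in V$, the function
$f_v(gH)=\xi(\pi(g^{-1})v)$ is finite under $K$ and under the centre $Z(\fg)$
of $U(\fg)$, hence analytic. By the Mostow decomposition,
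$(S,T)\mapsto\exp S\exp T\cdot o$ is an analytic diffeomorphism
\[
 \ii(\Lie K\cap\fp)\times(\Lie G\cap\fs\cap\fp)\longrightarrow X^d.
\]
Since $K_\C$ acts on $V$, we may define an analytic function by
\[
 f_v^d(\exp S\exp T\cdot o)=f_{\exp(-S)v}(\exp T\cdot H).
\]
The map $v\mapsto f^d_v$ is $C$-equivariant, and $f_v^d(o)=\xi(v)$. Near
their base points, $G/H$ and $X^d$ have the same complexification. The
holomorphic germs $\tilde f_v$ extending $f_v$ depend $\fg$-equivariantly on
$v$, and $\tilde f_v(kx)=\tilde f_{k^{-1}v}(x)$ for $k\in K_\C$ near the
identity. Hence $f_v^d=\tilde f_v$ near $o$. So $v\mapsto f_v^d$ is
$\fg$-equivariant near $o$, and by analyticity everywhere.
\end{proof}

The algebra $\bD$ of invariant differential operators on $X^d$, which is also
that of $G/H$, is isomorphic to $\C[\fa^*]^{W_\fa}$. The centre $Z(\fg)$ acts
on $C^\omega(X^d)$ through $\bD$, by pullback along the finite map
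\begin{equation}\label{eq:HC}
 \fa^*/W_\fa\longrightarrow\ft^*/W,\qquad\nu\longmapsto\nu+\rho_M.
\end{equation}
Let $E_\nu\subset C^\omega(X^d)$ be the joint eigenspace of $\bD$ with
parameter $\nu$. Lemma~\ref{lem:duality} identifies $\Hom_H(\pi,\C)_\nu$ with
$\Hom_{\fg,C}(V,E_\nu)$.

\begin{lemma}\label{lem:eigen}
If $\pi$ is distinguished, then $\Hom_H(\pi,\C)_\nu\ne0$ for some $\nu$. If
the infinitesimal character of $\pi$ is regular or $\sigma$ is split, then
$\Hom_H(\pi,\C)$ is the direct sum of these eigenspaces.
\end{lemma}
\begin{proof}
Let $J\subset Z(\fg)$ be the annihilator of $V$. The algebra $\bD$ acts on
$\Hom_H(\pi,\C)$ through the finite dimensional quotient $\bD/J\bD$. This
gives the first assertion. For the second it suffices to show that this
quotient is reduced.

If $\sigma$ is split, then \eqref{eq:HC} is an isomorphism and
$\bD/J\bD=\C$. If the infinitesimal character is regular, then
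$\C[\ft^*]/J\C[\ft^*]$ is a product of fields. So is its quotient
$\C[\fa^*]/J\C[\fa^*]$, obtained by restriction to $\rho_M+\fa^*$. The latter
contains $\bD/J\bD$, because $\bD$ is a direct summand of the $\bD$-module
$\C[\fa^*]$.
\end{proof}

Let $L_\nu$ be the line bundle on $Y_\R$ induced by the character
$man\mapsto a^{\nu-\rho}$, and let $\cB_\nu$ be its sheaf of hyperfunction
sections. Helgason's conjecture, proved in \cite{K6}, states that the Poisson
transform
\begin{equation}\label{eq:Poisson}
 \Gamma(Y_\R,\cB_\nu)\longrightarrow E_\nu,\qquad
 f\longmapsto\Bigl(g\mapsto\int_{K^d}f(gk)\,dk\Bigr),
\end{equation}
is a $G^d$-isomorphism for every dominant $\nu$.

The bundle $L_\nu$ extends to a holomorphic line bundle $\cL_\nu$, with an
action of $\fg$, on a tubular neighborhood $\Omega$ of $Y_\R$ in $Y$. The
group $G^d$ acts on its germ along $Y_\R$. Let $\DD_\nu$ be the homogeneous
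sheaf of twisted differential operators on $Y$ attached to the character
$\nu-\rho$ of $\Lie P_\C$. Over $\Omega$ its analytification is the sheaf of
differential operators on $\cL_\nu$, so it acts on $\cB_\nu$. Put
\[
 \Loc_\nu V=\DD_\nu\otimes_{U(\fg)}V.
\]
This is a $K_\C$-equivariant coherent $\DD_\nu$-module. All such modules are
regular holonomic, because $K_\C$ has finitely many orbits on $Y$
\cite{BB,Kashiwara}.

\begin{proposition}\label{prop:general}
For every irreducible $\pi$ and every dominant $\nu$,
\[
 \Hom_H(\pi,\C)_\nu\simeq\Hom_{\DD_\nu}(\Loc_\nu V,\cB_\nu)^C.
\]
\end{proposition}
\begin{proof}
Adjunction and \eqref{eq:Poisson} give $C$-equivariant isomorphisms
\[
 \Hom_{\DD_\nu}(\Loc_\nu V,\cB_\nu)=\Hom_\fg(V,\Gamma(Y_\R,\cB_\nu))
 \simeq\Hom_\fg(V,E_\nu).
\]
Take invariants and apply Lemma~\ref{lem:duality}.
\end{proof}

\section{Reduction to simple modules}\label{sec:local}
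Our next aim is to replace $\Loc_\nu V$ by a simple module. We use the
localization theorem of Beilinson and Bernstein \cite{BB} in the following
form. Let $\chi\in\ft^*$ satisfy
$\langle\chi,\alpha^\vee\rangle\notin\Z_{<0}$ for all positive roots
$\alpha$. On modules over the sheaf of operators on $\Fl$ twisted by
$\chi-\rho-\rho_M$, the functor $\Gamma$ is exact, and it is a left inverse
to localization. Each irreducible $(\fg,K)$-module with infinitesimal
character $\chi$ is the space of sections of a unique simple equivariant
module. If $\chi$ is also regular, then $\Gamma$ is an equivalence.

\subsection{Regular infinitesimal character}
\begin{lemma}\label{lem:dominant}
If $\nu$ is dominant and $\chi=\nu+\rho_M$ is regular, then
$\langle\chi,\alpha^\vee\rangle\notin\Z_{\le0}$ for every positive root
$\alpha$.
\end{lemma}
\begin{proof}
For a positive root of $\fm$ one has
$\langle\chi,\alpha^\vee\rangle=\langle\rho_M,\alpha^\vee\rangle>0$. Let
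$\alpha$ be any other positive root, and let $R$ be the set of coroots
congruent to $\alpha^\vee$ modulo the coroot lattice of $\fm$. The form $\nu$
takes a single value $z$ on $R$, and $\operatorname{Re}z\ge0$.

In the Langlands dual Lie algebra, the root spaces indexed by $R$ span a
module for the dual of $\fm\oplus\fa$. The principal $\mathfrak{sl}_2$ of
that Levi subalgebra has semisimple element $2\rho_M$. Thus, whenever
$\rho_M$ takes a value $-t\le0$ on $R$, it takes all the values
$-t,-t+1,\ldots,t$.

Suppose that $\langle\chi,\alpha^\vee\rangle=-j$ with $j\in\Z_{\ge0}$. Then
$z$ is real and $\langle\rho_M,\alpha^\vee\rangle=-j-z\le0$. Hence $\rho_M$
takes the value $-z$ at some element of $R$. The form $\chi$ vanishes there,
contrary to regularity.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $\nu$ be dominant with $\nu+\rho_M$ regular. Then $\Gamma(Y,\cM_\gamma)$
is irreducible for every $\gamma\in\cP_\nu$. For an irreducible
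$(\fg,K)$-module $V$, one has $\Loc_\nu V=\cM_\gamma$ if
$V=\Gamma(Y,\cM_\gamma)$, and $\Loc_\nu V=0$ if $V$ is not of this form.
\end{lemma}
\begin{proof}
The fibres of $p:\Fl\to Y$ are flag varieties. Hence $p^*$ is exact and fully
faithful, its image is closed under submodules, and it preserves global
sections. By Lemma~\ref{lem:dominant}, the functor $\Gamma$ on $\Fl$ is an
equivalence. This proves the first assertion.

For the second we may assume that $V$ has infinitesimal character
$\nu+\rho_M$. Let $\cV$ be its localization on $\Fl$, which is simple. For
every equivariant $\DD_\nu$-module $\cM$, the spaces of equivariant
homomorphisms satisfy
\[
 \Hom(\Loc_\nu V,\cM)=\Hom(V,\Gamma(Y,\cM))=\Hom(\cV,p^*\cM).
\]
If $\cV=p^*\cM_\gamma$, this is $\Hom(\cM_\gamma,\cM)$. If $\cV$ is not a
pullback, it is zero for all $\cM$.
\end{proof}

\subsection{Split involutions}
Suppose that $\sigma$ is split, so that $Y=\Fl$ and $\rho_M=0$. For dominant
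$\nu$, the roots orthogonal to $\nu$ are generated by simple roots. The
theory of the $\tau$-invariant \cite{Kashiwara,HMSW} then describes the
simple $\DD_\nu$-modules $\cN$ with $\Gamma(Y,\cN)=0$. For each of them there
is a simple root $\alpha$ with $\langle\nu,\alpha^\vee\rangle=0$ such that,
locally on the base of $p_\alpha$,
\begin{equation}\label{eq:null}
 \cN\simeq\cN_0\boxtimes\cO_{\PP^1}(-1).
\end{equation}

\begin{lemma}\label{lem:split}
Let $\sigma$ be split and $\nu$ dominant. If $V=\Gamma(Y,\cM_\gamma)\ne0$,
then
\[
 \Hom_{\DD_\nu}(\Loc_\nu V,\cB_\nu)=\Hom_{\DD_\nu}(\cM_\gamma,\cB_\nu).
\]
\end{lemma}
\begin{proof}
The natural map $\Loc_\nu V\to\cM_\gamma$ is surjective and induces the
identity on global sections. Since $\Gamma$ is exact, every composition
factor $\cN$ of its kernel has the form \eqref{eq:null}. It suffices to prove
that $\Hom_{\DD_\nu}(\cN,\cB_\nu)=0$.

The map $p_\alpha$ makes $Y_\R$ a bundle of circles $\PP^1(\R)$. Since
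$\langle\nu-\rho,\alpha^\vee\rangle=-1$, the sections of $L_\nu$ on such a
circle are the even functions on $\R^2\setminus\{0\}$ that are positively
homogeneous of degree $-1$. The sections of $\cO(-1)$ are the odd ones. As
modules over differential operators, the two bundles thus differ by the local
system with monodromy $-1$. By \eqref{eq:null}, the sheaf
$\sHom_{\DD_\nu}(\cN,\cB_\nu)$ is locally constant along every circle, with
monodromy $-1$. It has no nonzero global section.
\end{proof}

\section{Real cycles and their obstructions}\label{sec:cycles}
This section computes the hyperfunction solutions of $\cM_\gamma$, for
arbitrary $\nu$. The module $\cM_\gamma$ is the minimal extension of an
irreducible equivariant twisted connection on an orbit $O$. By definition,
$\kappa$ is the bundle on $O$ formed by the sections of $\cM_\gamma$
annihilated by the ideal of $O$. It has rank one, as one sees by pulling back
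to $\Fl$, where the stabilizers in $K_\C$ lie in Borel subgroups.

Let $r=\dim_\C Y$, and extend the orientation sheaf $\ori_{Y_\R}$ to
$\Omega$. For a regular holonomic module $\cM$, put
\[
 \Sol\cM=R\sHom_{\DD_\nu}(\cM,\cL_\nu)\otimes\ori_{Y_\R}[r].
\]
By the Riemann--Hilbert correspondence, $\Sol$ is an exact contravariant
functor to perverse sheaves on $\Omega$. It preserves minimal extensions and
exchanges the two kinds of restriction to a stratum. In particular,
\[
 \cS:=\Sol\cM_\gamma=\IC(\overline O\cap\Omega,\cE_\gamma)
\]
for a rank one local system $\cE_\gamma$ on $O\cap\Omega$. This is the local
system in \eqref{eq:spaces}.

\begin{lemma}\label{lem:solutions}
There is an $H^d$-equivariant isomorphism
$\Hom_{\DD_\nu}(\cM_\gamma,\cB_\nu)\simeq\IH(\gamma)$. Likewise, the
solutions on the complement of $\overline O\setminus O$ form the space
$Z(\gamma)$.
\end{lemma}
\begin{proof}
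Sato's definition of hyperfunctions gives
$\cB_\nu=R\Gamma_{Y_\R}(\cL_\nu)\otimes\ori_{Y_\R}[r]$. Consequently
\[
 R\sHom_{\DD_\nu}(\cM_\gamma,\cB_\nu)=R\Gamma_{Y_\R}\cS .
\]
Global cohomology in degree zero gives the first assertion. On $O$ one has
$\cS=\cE_\gamma[d]$, and
$H^d_{O_\R}(O\cap\Omega,\cE_\gamma)=H_d^{BM}(O_\R,\cE_\gamma)$.
\end{proof}

\subsection{Counting the cycles}
\begin{lemma}\label{lem:count}
One has $Z(\gamma)^C=Z(\gamma)^{H^d}$, and this space has dimension
$n(\gamma)$.
\end{lemma}
\begin{proof}
The space $Z(\gamma)$ consists of the sections of the $H^d$-equivariant rank
one local system
\[
 \cT=\cE_\gamma|_{O_\R}\otimes\ori_{O_\R}
 =\sHom_{\DD_\nu}(\cM_\gamma,\cB_\nu)|_{O_\R}.
\]
A connected group acts trivially on the sections of an equivariant local
system. This proves the first assertion.

Since $H^d$ is open in a real form of $K_\C$, it has finitely many orbits on
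$O_\R$, all of them open. The orbit of $y$ contributes one dimension to
$Z(\gamma)^{H^d}$ if $H^d_y$ acts trivially on $\cT_y$, and none otherwise.
This action factors through the component group. It can therefore be tested
on a maximal compact subgroup $F$ of $H^d_y$.

Let $\mathbf N$ be the normal bundle of $O_\R$ in $Y_\R$. In local
coordinates $(x,t)$ with $O=\{t=0\}$, the module $\cM_\gamma$ is generated by
a section of $\kappa$ killed by all $t_i$ and $\partial_{x_j}$. A solution
sends this section to a constant multiple of $\delta(t)$. Restricting
solutions to $\kappa$ thus gives an isomorphism of $H^d_y$-modules
\[
 \cT_y\simeq\kappa_y^*\otimes(L_\nu)_y\otimes\lvert\det\mathbf N_y\rvert.
\]
The compact group $F$ acts trivially on the last factor. It also acts
trivially on the second, because a compact subgroup of $P$ lies in $MN$.
Hence it acts trivially on $\cT_y$ exactly when it does so on $\kappa_y$.
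\end{proof}

\subsection{The boundary orbits}
Let $j:O'\to Y$ be the inclusion of an orbit in $\overline O\setminus O$. The
equivariant twisted connections on $O'$ form a semisimple category. Indeed,
they are the representations of a stabilizer on which its identity component
acts by a fixed character. We may therefore define integers
$\mu(\delta,\gamma)$ by
\begin{equation}\label{eq:mu}
 \mathcal H^{-1}(j_*j^*\cM_\gamma)\simeq
 \bigoplus_{\delta=(O',\kappa')}\cM_\delta^{\oplus\mu(\delta,\gamma)}
 \qquad\text{off }\overline{O'}\setminus O'.
\end{equation}
Here $j^*$ is the left adjoint of the direct image $j_*$ of holonomic
complexes.

List the orbits in $\overline O$ as $O=O_0,O_1,\ldots,O_m$, in order of
nonincreasing dimension. Put $d_i=\dim_\C O_i$, and set
\[
 U_i=(O_0\cup\dots\cup O_i)\cap Y_\R,\qquad Z_i=H^0_{U_i}(\cS).
\]
Thus $Z_0=Z(\gamma)$ and $Z_m=\IH(\gamma)$.

\begin{proposition}\label{prop:obstruction}
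For $1\le i\le m$ there is an exact sequence of $C$-modules
\begin{equation}\label{eq:exact}
 0\longrightarrow Z_i\longrightarrow Z_{i-1}
 \xrightarrow{\ \partial_i\ }
 \bigoplus_{\delta=(O_i,\kappa')}Z(\delta)^{\oplus\mu(\delta,\gamma)}.
\end{equation}
Let $y$ be a real point of $O_i$, and let $S_y$ be the link of $O_i$ in
$\overline O$, taken in a $\tau$-stable transverse slice at $y$. The value of
$\partial_iz$ at $y$ is the class of $z\cap S_y$ in
$\IH_{d-d_i-1}(S_y,\cE_\gamma)$.
\end{proposition}
\begin{proof}
Let $j$ be the inclusion of $O_i$. The complex $j^!\cS$ has locally constant
cohomology sheaves. They vanish in degrees at most $-d_i$, by the cosupport
condition for an intersection complex. Applying $\Sol$ to \eqref{eq:mu} gives
\[
 \mathcal H^{1-d_i}(j^!\cS)\simeq
 \bigoplus_\delta\cE_\delta^{\oplus\mu(\delta,\gamma)}.
\]
If $(O_i)_\R$ is nonempty, it has real codimension $d_i$ in $O_i$.
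Multiplication by $\ii$ identifies its normal bundle with its tangent bundle.
The Thom isomorphism gives
\[
 R\Gamma_{(O_i)_\R}(j^!\cS)=(j^!\cS)|_{(O_i)_\R}\otimes\ori_{(O_i)_\R}[-d_i].
\]
This complex lies in degrees at least one. Therefore
\[
 H^0_{(O_i)_\R}(\cS)=0,\qquad
 H^1_{(O_i)_\R}(\cS)=\bigoplus_\delta Z(\delta)^{\oplus\mu(\delta,\gamma)}.
\]
The set $(O_i)_\R$ is closed in $U_i$, with complement $U_{i-1}$. The long
exact sequence of local cohomology now yields \eqref{eq:exact}.

The class $\partial_iz$ is a section of a local system. Its value at $y$ may
be computed on the transverse slice, which is the cone over $S_y$. For this
cone, the first cohomology of the intersection complex with support at the
vertex is $\IH_{d-d_i-1}(S_y,\cE_\gamma)$. The connecting map restricts a
class to $S_y$ and forgets that it is supported on the real points. This is
the second assertion.
\end{proof}

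\subsection{Smaller flag varieties}\label{sec:smaller}
Let $P'\supset P$ be a parabolic subgroup of $G^d$, and suppose that
$\nu-\rho$ is orthogonal to the roots of its Levi factor. Then $L_\nu$ and
$\DD_\nu$ descend along $p:Y\to Y'=G_\C/P'_\C$. The arguments of this section
did not use the minimality of $P$, so they apply on $Y'$. Hyperfunction
solutions of $p^*\cM'$ are locally pulled back from solutions of $\cM'$, and
the fibre $P'/P$ of $Y_\R\to Y'_\R$ is connected. Hence
\begin{equation}\label{eq:pullback}
 \Hom_{\DD_\nu}(p^*\cM',\cB_\nu)=\Hom_{\DD'_\nu}(\cM',\cB'_\nu),
\end{equation}
where the primes refer to $Y'$.

\section{Closed orbits}\label{sec:closed}
Here we treat the modules attached to a maximal pair $(\fq,\lambda)$. Let
$Y'$ be the variety of parabolic subalgebras conjugate to $\bar\fq$, and let
$I$ be the set of simple roots of its Levi factor. The orbit
$S=K_\C\cdot\bar\fq=K\cdot\bar\fq$ is closed in $Y'$, with normal space
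$\fu\cap\fs$. By the duality theorem for cohomological induction
\cite{Oshima},
\[
 A_\fq(\lambda)=\Gamma(Y',\cM'),
\]
where $\cM'$ is the simple module supported on $S$, twisted by $\lambda$,
whose line bundle $\kappa$ has fibre $\lambda\otimes\det(\fu\cap\fs)$. We
also regard $\lambda$ as a dominant weight of $\ft$. Let $\widetilde S$ be
the preimage of $S$ in $\Fl$.

\begin{lemma}\label{lem:type}
The set $I$ consists of the simple roots $\alpha$ such that
$\langle\lambda,\alpha^\vee\rangle=0$ and $\widetilde S$ is a union of fibres
of $p_\alpha$.
\end{lemma}
\begin{proof}
Let $I'\supset I$ be the set just described. It is $\theta$-stable, because
$\theta$ preserves $\widetilde S$ and $\lambda$. It therefore defines a
$\theta$-stable parabolic subalgebra $\fq'=\fl'\oplus\fu'\supset\fq$, and
$\widetilde S$ is also the preimage of $K_\C\cdot\overline{\fq'}$. Comparing
codimensions gives $\fu'\cap\fs=\fu\cap\fs$. Maximality forces $I'=I$.
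\end{proof}

The variety $Y'$ need not have real points for $G^d$. We isolate the
condition that allows Section~\ref{sec:smaller} to be used:
\begin{equation}\tag{R}\label{eq:R}
 \lambda\in\fa^*,\quad\text{and}\quad Y'=G_\C/P'_\C
 \text{ for a parabolic subgroup }P'\supset P\text{ of }G^d.
\end{equation}
If $\fq'$ is $\theta$-stable, then $\tau\overline{\fq'}=\sigma\fq'$. Thus the
$\tau$-stable members of $S$ are the subalgebras $\overline{\fq'}$ with
$\fq'\in\Ad(K)\fq$ and $\sigma\fq'=\overline{\fq'}$.

\begin{lemma}\label{lem:R}
Condition \eqref{eq:R} holds in each of the following cases.
\begin{enumerate}
\item $n(\fq,\lambda)\ne0$.
\item $A_\fq(\lambda)=\Gamma(Y,\cM_\gamma)$ for a dominant $\nu$ and some
$\gamma=(O,\kappa)\in\cP_\nu$ with $O_\R\ne\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), choose $\fq'=\fl'\oplus\fu'$ in an orbit that is counted, and
let $\lambda'$ be the corresponding conjugate of $\lambda$. Then
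$\overline{\fq'}$ is the complexified Lie algebra of a parabolic subgroup of
$G^d$, with $\sigma$-stable Levi factor $\fl'$. This gives the second part of
\eqref{eq:R}. The involution $\sigma$ carries $\fu'\cap\fs$ onto its dual
$\overline{\fu'}\cap\fs$. Hence $\fl'\cap\fk\cap\fh$ has trace zero on
$\fu'\cap\fs$, and the condition on the stabilizer makes $\lambda'$ vanish on
$\fl'\cap\fk\cap\fh$. It also vanishes on $\fl'\cap\fs$, hence on
$\fl'\cap\fh$. After conjugation by $K^d$, the parabolic subgroup contains
$P$ and $\fl'\cap\fh$ contains $\fm$. Thus $\lambda\in\fa^*$.

In case (ii), $\nu+\rho_M$ is regular and integral. By
Lemma~\ref{lem:dominant} it is dominant, so $\lambda=\nu-\rho\in\fa^*$. The
localization of $A_\fq(\lambda)$ on $\Fl$ is pulled back both from $Y$ and
from $Y'$. Hence $\widetilde S$ is the preimage of $\overline O$. By
Lemma~\ref{lem:type}, the set $I$ contains the simple roots of $\fm$. Since
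$O$ has a real point, $\tau$ preserves $O$ and $\widetilde S$. It permutes
the fibrations $p_\alpha$ by a diagram involution which preserves the
restrictions of the simple roots to $\fa$, and therefore preserves the
numbers $\langle\lambda,\alpha^\vee\rangle$. Lemma~\ref{lem:type} shows that
$I$ is stable under this involution. So the parabolic subgroup of type $I$
containing $P_\C$ is $\tau$-stable.
\end{proof}

\begin{proposition}\label{prop:closed}
Assume \eqref{eq:R}, and put $\nu=\lambda+\rho$. Then
$A_\fq(\lambda)=\Gamma(Y,\cM_\gamma)$ for some $\gamma\in\cP_\nu$, and
$\dim\IH(\gamma)^C=n(\fq,\lambda)$.
\end{proposition}
\begin{proof}
Take $\cM_\gamma=p^*\cM'$. By \eqref{eq:pullback} we may compute on $Y'$.
There the orbit $S$ has no boundary, so the dimension is given by
Lemma~\ref{lem:count}. The stabilizer in $H^d$ of a point of $S_\R$ contains
the identity component of a minimal parabolic subgroup of $H^d$. By the
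Iwasawa decomposition, $C$ is transitive on each $H^d$-orbit in $S_\R$, and
its stabilizers are maximal compact in those of $H^d$. The resulting count is
$n(\fq,\lambda)$.
\end{proof}

\section{Complex symmetric pairs}\label{sec:complex}
Throughout this section $G$ is a complex group and $H=G^\sigma$, as in
Corollary~\ref{cor:complex}. Let $c$ be a compact conjugation of $G$
commuting with $\sigma$. Embed $G$ in $G_\C=G\times G$ by $g\mapsto(g,c(g))$.
Then $\theta$ exchanges the factors, $K_\C$ is the diagonal, and $H^d$ is the
diagonal of $G_1\times G_1$. Moreover $Y=Y_1\times Y_1$. Let $y_1$ be the
base point of $Y_1$.

\subsection{Bruhat orbits}
By the relative Bruhat decomposition \cite[\S5]{BT}, the $K_\C$-orbits with
real points are the distinct orbits $O_w$ of $(y_1,wy_1)$, for $w\in W_1$.
Each $(O_w)_\R$ is a single $G_1$-orbit. If $m_\beta$ is the multiplicity of
the restricted root $\beta$, then
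\begin{equation}\label{eq:dimension}
 \dim O_w=\dim Y_1+\sum_{\beta>0,\ w^{-1}\beta<0}m_\beta .
\end{equation}

\begin{lemma}\label{lem:bruhat}
If $\nu'+w\nu''\in\Lambda$, there is exactly one $\gamma_w\in\cP_\nu$
supported on $O_w$, and $n(\gamma_w)=1$. All other $\gamma\in\cP_\nu$ have
$n(\gamma)=0$.
\end{lemma}
\begin{proof}
The stabilizer of $(y_1,wy_1)$ in $K_\C$ is connected, with Levi factor
$(M_1A_1)_\C$. The stabilizer in $G_1$ has maximal compact subgroup $M_1$.
The normal space to $O_w$ is the sum of the restricted root spaces with
$\beta>0$ and $w^{-1}\beta>0$. Its determinant has differential
$\rho_1+w\rho_1$. Hence a parameter on $O_w$ is an algebraic character of
$(M_1A_1)_\C$ with differential
\[
 (\nu'-\rho_1)+w(\nu''-\rho_1)+(\rho_1+w\rho_1)=\nu'+w\nu''.
\]
There is at most one such character. It exists and is trivial on $M_1$
exactly when $\nu'+w\nu''\in\Lambda$.
\end{proof}

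Let $\cN_w$ be the simple $\DD_{\nu''}$-module on $Y_1$ obtained by minimal
extension from the Schubert cell $(N_1)_\C\,wy_1$. The real cell $N_1wy_1$ is
a Euclidean space, so it carries one real cycle up to a scalar. This is the
twisted fundamental cycle of Corollary~\ref{cor:complex}. The proofs of
Lemma~\ref{lem:solutions} and of the injectivity in \eqref{eq:exact} apply
unchanged to the orbits of $(P_1)_\C$. Hence
$\Hom_{\DD_{\nu''}}(\cN_w,\cB_{\nu''})$ has dimension one if this cycle lifts
to intersection homology, and is zero otherwise.

\begin{proposition}\label{prop:wave}
Let $\nu$ be dominant with $\nu+\rho_M$ regular, and let
$\nu'+w\nu''\in\Lambda$. Then
$\IH(\gamma_w)^C\simeq\Hom_{\DD_{\nu''}}(\cN_w,\cB_{\nu''})$. This space is
nonzero exactly when $U(\fg_1)e_{w\nu''}$ is irreducible.
\end{proposition}
\begin{proof}
Local sections of $G_1\to(Y_1)_\R$ trivialize the first projection of $Y$. In
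such a trivialization, $\cM_{\gamma_w}$ is the exterior product of a rank one
connection with $\cN_w$. Its $G_1$-invariant solutions are thus the solutions
of $\cN_w$ that are fixed by the induced action of $P_1$. The solutions of
$\cN_w$ embed in the line of cycles on the real cell. The group $P_1$ acts
trivially on this line, since $n(\gamma_w)=1$. This proves the isomorphism.

Put $V_w=\Gamma(Y_1,\cN_w)$. By Lemma~\ref{lem:dominant} and \cite{BB}, this
is the simple module generated by a vector that is killed by
$\Lie(M_1N_1)$ and has $\fa_1$-weight
\[
 w(\nu''-\rho_1)+(\rho_1+w\rho_1)=w\nu''+\rho_1.
\]
The proof of Lemma~\ref{lem:regular} gives $\cN_w=\Loc_{\nu''}V_w$. Hence, by
\eqref{eq:Poisson}, the space in question is $\Hom_{\fg_1}(V_w,E_{\nu''})$.
Up to a scalar, $e_{w\nu''}$ is the only $N_1$-invariant function on
$G_1/K_1$ with the displayed weight. It is $M_1$-invariant and belongs to
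$E_{\nu''}$. So $V_w$ embeds in $E_{\nu''}$ exactly when this function
generates an irreducible module.
\end{proof}

\subsection{An obstruction of high codimension}
Let $G=\SO_n(\C)$ with $n$ even, and let $Q$ be the quadric of isotropic
lines. The divisor
\[
 D=\{(x,y)\in Q\times Q:\langle x,y\rangle=0\}
\]
is singular along the diagonal. Let $\cM$ be the intersection cohomology
module of $D$, tensored with $\cO(1,1)$. Its global sections define an
irreducible representation $\pi_D$ of $G$ with regular integral infinitesimal
character.

\begin{proposition}\label{prop:quadric}
Let $n=p+q$ be even with $p,q\ge3$, and let
$H=\mathrm S(\Or_p(\C)\times\Or_q(\C))$. Then $\Hom_H(\pi_D,\C)$ has
dimension one if $p$ is odd, and is zero if $p$ is even.
\end{proposition}
\begin{proof}
Here $G_1=\SO(p,q)$. By Lemma~\ref{lem:dominant}, only one dominant $\nu$
gives the infinitesimal character of $\pi_D$. By Lemmas~\ref{lem:eigen}
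and~\ref{lem:regular}, Proposition~\ref{prop:general}, and
\eqref{eq:pullback}, we must find the $G_1$-invariant solutions of $\cM$ on
$Q_\R\times Q_\R$. They take values in hyperfunctions on the product of two
real isotropic cones, even and positively homogeneous of degree one in each
variable.

The divisor $D$ consists of two orbits, the diagonal and its complement $O$.
The group $G_1$ is transitive on $O_\R$. Off the diagonal,
$\cM=\cO(1,1)(*D)/\cO(1,1)$. Send a meromorphic section to the difference of
its boundary values from $\pm\operatorname{Im}\langle x,y\rangle>0$. The
section is odd in $x$, and $x\mapsto-x$ exchanges the two boundary values.
The difference is therefore even in $x$, and likewise in $y$. This is a
nonzero invariant real cycle, unique up to a scalar.

It remains to compute its obstruction along the diagonal. The transverse
slice is the cone $\sum z_j^2=0$ in $\C^{n-2}$, with real points in
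$\R^{p-1}\oplus\ii\R^{q-1}$. Writing $z=u+\ii v$ identifies its link with the
Stiefel manifold $S$ of orthonormal pairs $(u,v)$ in $\R^{n-2}$. The real
link is the connected manifold $S^{p-2}\times S^{q-2}$. By
Proposition~\ref{prop:obstruction}, the cycle lifts exactly when this
manifold is zero in $H_{n-4}(S,\C)$.

The space $S$ is an $S^{n-4}$-bundle over $S^{n-3}$, so
$\dim H^{n-4}(S,\C)\le1$. The vector bundle $\{u,v\}^\perp$ restricts to the
tangent bundle of each fibre. Since $n$ is even, its Euler class is nonzero
and spans $H^{n-4}(S,\C)$. On the real link this bundle is again the tangent
bundle. Its Euler number there is $\chi(S^{p-2})\chi(S^{q-2})$, which is $0$
for odd $p$ and $4$ for even $p$.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The decomposition into eigenspaces is Lemma~\ref{lem:eigen}. Fix a dominant
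$\nu$ such that $\pi$ has infinitesimal character $\nu+\rho_M$. In the
regular case, Proposition~\ref{prop:general} and Lemma~\ref{lem:regular} show
that $\Hom_H(\pi,\C)_\nu=0$ unless $\pi=\pi_\gamma$ for some $\gamma$. In the
split case $Y=\Fl$, so $\pi$ always has this form. For $\pi=\pi_\gamma$, the
same proposition and Lemma~\ref{lem:regular} or~\ref{lem:split} give
\[
 \Hom_H(\pi_\gamma,\C)_\nu\simeq\Hom_{\DD_\nu}(\cM_\gamma,\cB_\nu)^C.
\]
Now (i) follows from Lemma~\ref{lem:solutions}. Take $C$-invariants in the
sequences \eqref{eq:exact}. They exhibit $\IH(\gamma)^C$ as the last term of
a decreasing chain of subspaces of $Z(\gamma)^C$. Each term is the kernel of
the link map $\partial_i$ on the preceding one. Lemma~\ref{lem:count},
applied to $\gamma$ and to each $\delta$, gives the dimensions in (ii) and
(iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cohom}]
If \eqref{eq:R} fails, both sides vanish, by Lemma~\ref{lem:R} and
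Theorem~\ref{thm:main}. If it holds, Lemma~\ref{lem:dominant} shows that
$\nu=\lambda+\rho$ is the only dominant parameter with the correct
infinitesimal character. The formula then follows from
Theorem~\ref{thm:main}(i) and Proposition~\ref{prop:closed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
Put $\pi_w=\pi_{\gamma_w}$. Theorem~\ref{thm:main} and Lemma~\ref{lem:bruhat}
give the list of representations and the bound on the dimension. The
equivalences follow from Proposition~\ref{prop:wave} and the paragraph before
it.

Suppose finally that $\nu+\rho_M$ is integral and all $m_\beta$ are even. The
orbit $O_w$ is simply connected. So, up to a line bundle, $\cM_{\gamma_w}$ is
the untwisted intersection cohomology module of $\overline{O_w}$. The parity
vanishing theorem for Schubert varieties \cite{KL} gives
$\mu(\delta,\gamma_w)=0$ whenever the orbit of $\delta$ has even codimension
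in $\overline{O_w}$. By \eqref{eq:dimension}, this covers every boundary
orbit with a real point. Both bounds in Theorem~\ref{thm:main}(iii) are then
equal to one.
\end{proof}

\end{document}
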